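\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\setlist[itemize]{leftmargin=*}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\vfd}{\mathbf{v}}
\newcommand{\cone}{\mathbf{c}}
\newcommand{\uno}{\mathbf{1}}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
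\newtheorem{corollary}[definition]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Stationary varifolds with a continuous parametrization]
{The regularity of two-dimensional stationary varifolds with a continuous parametrization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a two-dimensional varifold which is parametrized by a continuous map on a closed oriented surface, and is stationary locally in the domain, is a finite sum of branched minimal immersions with constant multiplicities. We assume no conformality, Sobolev regularity, integrality, rectifiability or density bound.

In particular, the regularity theorem of Pigati and Rivi\`ere holds for every positive measurable multiplicity of finite mass. We also obtain a constancy theorem for topological surfaces and an application to the conductivity equation.
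\end{abstract}

\maketitle

\section{Introduction}

Minimal surfaces have been studied in two different ways since the first solutions of Plateau's problem. One can regard a surface as a map, which keeps track of its topology, or as a measure, which gives better compactness properties. The second point of view leads to \emph{stationary varifolds}, whose basic theory is due to Almgren and Allard \cite{allard}.

Stationary varifolds can be singular, as three half-planes meeting at equal angles show. For integer multiplicity, Allard proved regularity on a dense open subset of the support. Two recent preprints \cite{oai1,oai2} announce that, in Euclidean space, the singular set is negligible and in fact has codimension at least one. With real multiplicity the situation is worse, and infinitely complicated singularities occur already in dimension one \cite{allalm}. Without a lower bound on the density, a stationary $2$-varifold need not even be rectifiable.

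Rivi\`ere's viscosity approach to min-max problems \cite{rivminmax} produces objects lying between maps and measures. A \emph{parametrized stationary varifold} consists of a closed connected Riemann surface $\Sigma$, a nonconstant weakly conformal map $\Phi\in W^{1,2}(\Sigma,\M)$ and a multiplicity $N\in L^\infty(\Sigma,\mathbb N\setminus\{0\})$. For almost every domain $\omega\subseteq\Sigma$, the varifold $\vfd_\omega$ induced by $\Phi|_\omega$ and $N|_\omega$ is required to be stationary away from $\Phi(\de\omega)$. Here $\M$ is a closed Riemannian manifold or a Euclidean space. Building on the case of constant $N$ \cite{rivtarget}, Pigati and Rivi\`ere \cite{pr} proved that $\Phi$ is a branched minimal immersion and that $N$ is constant. Their theorem is an ingredient of the multiplicity one results in \cite{prmult,gaiali}, and it has a free boundary counterpart \cite{pigati}.

The proof in \cite{pr} makes essential use of its hypotheses. Integrality makes the tangent cones polyhedral and permits an induction on the density. The bounds on $N$, together with conformality, make the blow-ups of $\Phi$ quasiconformal. We show that none of these hypotheses is needed.

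We consider a merely continuous map $\Phi:\Sigma\to\M$ and an arbitrary Radon measure $V$ on the pairs $(x,S)$, where $x\in\Sigma$ and $S\subseteq T_{\Phi(x)}\M$ is a $2$-plane. The part of $V$ over an open set $\omega$ pushes forward to a varifold $\vfd_\omega$. If each $\vfd_\omega$ is stationary away from $\Phi(\de\omega)$, we call $(\Sigma,\Phi,V)$ a \emph{continuously parametrized stationary varifold} (Definition \ref{def}). Recall that a map is \emph{light} if its fibers are totally disconnected. Our main result combines Theorems \ref{closed} and \ref{light}.

\begin{thm*}
Let $(\Sigma,\Phi,V)$ be a continuously parametrized stationary varifold, with $\Sigma$ a connected oriented surface and $V\neq0$.
\begin{itemize}
\item If $\Sigma$ is closed, then $\vfd_\Sigma$ is a finite sum, with constant positive coefficients, of the varifolds of branched minimal immersions $\Psi_i:\Sigma_i\to\M$ of closed Riemann surfaces. Moreover, $\sum_i\operatorname{genus}(\Sigma_i)\le\operatorname{genus}(\Sigma)$.
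\item If $\Phi$ is light, then $\Sigma$ has a complex structure for which $\Phi$ is a branched minimal immersion, and $V$ has constant multiplicity.
\end{itemize}
\end{thm*}

The first statement is optimal, since every such sum occurs (Remark \ref{converse}). For weakly conformal maps no reparametrization is needed, and continuity need not be assumed. This gives the following extension of the main theorem of \cite{pr} (Theorem \ref{sobolev}).

\begin{thm*}
Let $\Sigma$ be a closed connected Riemann surface and let $\Phi\in W^{1,2}(\Sigma,\M)$ be nonconstant and weakly conformal. Let $N:\Sigma\to(0,\infty)$ be any measurable function with $\int_\Sigma N|d\Phi|^2<\infty$. If $\vfd_\omega$ is stationary away from $\Phi(\de\omega)$ for almost every domain $\omega$, then $\Phi$ is a smooth branched minimal immersion and $N$ is a.e.\ constant.
\end{thm*}

When $\Phi$ is an inclusion, stationarity localizes automatically. We thus get a statement about unparametrized varifolds (Corollary \ref{constancy}).

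\begin{corollary*}
Suppose that a nonzero stationary $2$-varifold is supported in a connected, properly embedded topological surface. Then this surface is smooth and minimal outside a discrete set of branch points, and the multiplicity is constant. In particular, a continuous map from a planar domain to $\R^k$ whose graph carries a nonzero stationary varifold is real analytic.
\end{corollary*}

Branch points do occur, as in the curve $\{z^2=w^3\}\subset\C^2$. The statement fails in higher dimension even for Lipschitz graphs, because of the Lawson--Osserman cone \cite{lo}. The closest earlier results that we know concern Lipschitz graphs: the constancy theorem of Duggan \cite{duggan}, valid in all dimensions, and the two-dimensional regularity theorems of Hirsch, Mooney and Tione \cite{hmt} and of Dimler \cite{dimler}. The last two assume less than stationarity, so they neither imply the corollary nor follow from it.

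Finally, in \cite[Section~6]{pr} it is shown that weakly conformal solutions $\Phi$ of $\dv(N\nabla\Phi)=0$, with $N$ bounded between positive constants, are harmonic if either $N$ is integer-valued or the target is $\R^2$. Theorem \ref{cond} covers real $N$ and every target $\R^q$.

Our proof does not use the regularity theorems of \cite{rivtarget,pr}, or \cite{oai1,oai2}, but it owes several ideas to earlier work. From \cite{pr} we take the density attached to a component of a fiber. We also take the principle, going back to Moore's triod theorem \cite{moore}, that the topology of the domain forbids junctions. We control supports through the maximum principle, as White does in \cite{white}. The improvement of flatness follows the scheme of Savin \cite{savin} (see also \cite{dgs}). In place of his Harnack inequality we use the fact that suitable curves in a disc must cross, in the spirit of the classical planar Harnack inequality \cite{serrin}. Lemma \ref{arcs} is a form of the duality between capacity and families of curves (cf.\ \cite{fuglede}).

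The paper is organized as follows.
\begin{itemize}
\item Section \ref{first} introduces the density $\Theta$ and the maximum principle. It shows that small loops bound discs with small image, except near countably many fiber components.
\item Section \ref{flat} proves an $\eps$-regularity theorem with no hypothesis on the mass: a flat disc whose boundary runs once around a square is a single smooth sheet.
\item Section \ref{blow} blows up the varifold at the scale of two nearby points with almost the same positive density. Lifting three arcs from the limit cone shows that the cone is a plane and produces such a square.
\item Section \ref{general} shows that there are always uncountably many points of positive density, and then proves the main results.
\item Section \ref{condsec} treats the conductivity equation. The appendix contains three elementary facts about curves on surfaces.
\end{itemize}

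\section{First properties of continuously parametrized stationary varifolds}\label{first}

Let $\M\subseteq\R^q$, $q\ge3$, be a smooth compact submanifold without boundary or an affine subspace. For a $2$-plane $S\subseteq T_p\M$, let $H(p,S)\perp T_p\M$ be the trace over $S$ of the second fundamental form. A $2$-varifold $\vfd$ in $\M$ is stationary in $\M\cap B$, for $B\subseteq\R^q$ open, if
\begin{equation}\label{stat}
\int(\dv_SZ+H\cdot Z)\,d\vfd=0\qquad\text{for all }Z\in C^1_c(B,\R^q).
\end{equation}
We fix $h>0$ with $|H|\le h$. Then $\vfd$ has \emph{mean curvature at most $h$} in $B$, meaning that $|\int\dv_SZ\,d\vfd|\le h\int|Z|\,d\|\vfd\|$. We use three facts from \cite{allard}, all valid for general varifolds.
\begin{itemize}
\item \emph{Monotonicity.} If the mean curvature is at most $h$ in $B_{r_0}(p)$, then $e^{hr}r^{-2}\|\vfd\|(B_r(p))$ is nondecreasing for $r\le r_0$. If $h=0$ and this ratio is constant, then $p'-p\in S$ for $\vfd$-a.e.\ $(p',S)$ in the ball.
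\item \emph{Constancy.} A stationary varifold supported in a connected smooth surface is a constant multiple of that surface.
\item \emph{Rectifiability.} A varifold with bounded mean curvature and with positive density $\|\vfd\|$-a.e.\ is rectifiable.
\end{itemize}
Throughout, $\Sigma$ is a connected oriented surface without boundary, with an auxiliary triangulation and metric. Jordan curves in $\Sigma$ are taken piecewise linear.

\begin{definition}[continuously parametrized stationary varifold]\label{def}
Let $\Phi:\Sigma\to\M$ be continuous, and assume that the connected components of its fibers are compact. This is automatic if $\Sigma$ is closed or $\Phi$ is light. Let $V$ be a nonnegative Radon measure on
\[ \{(x,S):x\in\Sigma,\ S\subseteq T_{\Phi(x)}\M\text{ a $2$-plane}\}. \]
For an open set $\omega\Subset\Sigma$, let $\vfd_\omega$ be the image under $(x,S)\mapsto(\Phi(x),S)$ of the part of $V$ over $\omega$. We call $(\Sigma,\Phi,V)$ a \emph{continuously parametrized stationary varifold} if every $\vfd_\omega$ is stationary in $\M\setminus\Phi(\de\omega)$.
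\end{definition}

Fix such a triple and let $\mu$ be the projection of $V$ on $\Sigma$. Let $U(x,r)$ be the component of $\Phi^{-1}(B_r(\Phi(x)))$ containing $x$. A compact component of a fiber has arbitrarily small neighborhoods whose boundary misses the fiber. Hence, as $r\to0$, the sets $U(x,r)$ become relatively compact and shrink to the component $[x]$ of the fiber through $x$. We call $[x]$ the \emph{class} of $x$. Radii will always be so small that $U(x,r)\Subset\Sigma$. Then $\vfd_{U(x,r)}$ satisfies \eqref{stat} in $B_r(\Phi(x))$.

Let $d(x,x')$ be the infimum of $\diam\Phi(\gamma)$ over the paths $\gamma$ from $x$ to $x'$. This is a continuous pseudometric, and
\[ \{d(x,\cdot)<r\}\subseteq U(x,r)\subseteq\{d(x,\cdot)<2r\}. \]
It makes the set $Y$ of classes a separable, locally compact metric space, on which $\Phi$ is $1$-Lipschitz. We write $[A]\subseteq Y$ for the image of $A\subseteq\Sigma$. The projection $\Sigma\to Y$ is proper and has connected fibers, so preimages of connected sets are connected.

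\begin{definition}[support and density]
We set
\[ X:=\{x\in\Sigma:\mu(U(x,r))>0\text{ for all }r>0\},\qquad\Theta(x):=\lim_{r\to0}\frac{\mu(U(x,r))}{\pi r^2}. \]
\end{definition}

The set $X$ is a closed union of classes and carries $\mu$. It may be a proper subset of $\Sigma$. Outside $\Phi(\de\omega)$, the support of $\|\vfd_\omega\|$ equals $\Phi(X\cap\omega)$.

For $s<r$ we have $\mu(U(x,s))\le\|\vfd_{U(x,r)}\|(B_s(\Phi(x)))$. Therefore
\begin{equation}\label{mono}
r\mapsto e^{hr}r^{-2}\mu(U(x,r))\quad\text{is nondecreasing.}
\end{equation}
It follows that $\Theta$ is well defined and upper semicontinuous on $Y$, and that $\mu(U(x,r))\le Cr^2$ locally uniformly in $x$. The function $\Theta$ corresponds to $\tilde N$ in \cite{pr}. Here it could a priori vanish identically.

\begin{definition}[regular points]
A point $x\in X$ is \emph{regular} if $\Phi$ maps a neighborhood of $[x]$ in $[X]$ homeomorphically onto a smooth embedded minimal surface of $\M$. The set of regular points is denoted by $R$.
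\end{definition}

The set $R$ is a relatively open union of classes in $X$, and it depends on $V$ only through $X$. By the constancy theorem, $\Theta$ is positive and locally constant on $R$, and over $R$ the varifold is the minimal immersion $\Phi:[R]\to\M$ with multiplicity $\Theta$.

We call a $C^2$ function $f$ a \emph{barrier} at $p$ if $\tr_SD^2f(p)>h|\nabla f(p)|$ for every $2$-plane $S\subseteq\R^q$. The following lemma is well known (see \cite{white}).

\begin{lemma}[maximum principle]\label{mp}
Let $\vfd$ have mean curvature at most $h$ near $p\in\spt\|\vfd\|$, and let $f$ be a barrier at $p$. Then $p$ is not a local maximum point of $f$ on $\spt\|\vfd\|$.
\end{lemma}

\begin{proof}
Otherwise, subtracting $|\cdot-p|^4$ makes the maximum strict. Let $\chi$ be smooth and nondecreasing, with $\chi(f(p))>0$ and $\chi=0$ below $f(p)-\delta$. For small $\delta$, the field $Z=\chi(f)\nabla f$ can be localized near $p$ without changing it on the nearby support. It satisfies $\dv_SZ\ge h|Z|$ there, with strict inequality near $p$. This is a contradiction.
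\end{proof}

We need two families of barriers. First, for $|\xi|=1$, the function $\xi\cdot p+h|p-p_0|^2$ is a barrier on $B_{1/h}(p_0)$. This gives a convex hull property: if $\Phi(\bar\omega)\subseteq B_{1/h}(p_0)$ and $\Phi(\de\omega)\subseteq B_r(p_0)$, then
\begin{equation}\label{hull}
\Phi(X\cap\omega)\text{ lies within distance }hr^2\text{ of the convex hull of }\Phi(\de\omega).
\end{equation}
For the same reason, if $\Sigma$ is closed and $V\ne0$, then $\Phi(\Sigma)$ is not contained in a ball of radius $1/h$.

Second, let $\phi'(t)=e^{2ht}/t$. For $t\le1/h$ we have $\phi''\le\phi'/t$ and $\phi''+\phi'/t=2h\phi'$. Hence, for a nonempty finite set $F$, the function
\begin{equation}\label{logbar}
f_F(p):=\sum_{a\in F}\phi(|p-a|)
\end{equation}
is a barrier at each $p\notin F$ lying within distance $1/h$ of all points of $F$. It tends to $-\infty$ at $F$.

We call $x\in X$ \emph{tame} if, for some $r>0$, every Jordan curve in $U(x,r)$ bounds a disc $\Delta\Subset\Sigma$ with $\Phi(\bar\Delta)\subseteq B_{1/h}(\Phi(x))$. If $\Phi$ is light, then all points of $X$ are tame.

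\begin{lemma}[most points are tame]\label{tame}
Only countably many classes in $[X]$ are not tame.
\end{lemma}

\begin{proof}
Otherwise, infinitely many such classes lie in the interior of a compact connected subsurface $\Sigma_0$. Let $\eta:=1/(10h)$. Call an open set $\omega\subseteq\Sigma_0$ \emph{large} if it contains a point $x$ with $\dist(\Phi(x),\Phi(\de\omega))\ge\eta$. By uniform continuity, a large set contains a ball of a fixed radius. So there is $m$ such that no $m$ large sets are pairwise disjoint.

Take $k=k(\Sigma_0,m)$ from Lemma \ref{curves}. Choose points $x_1,\dots,x_k\in X$ which are not tame and have pairwise disjoint neighborhoods $U(x_i,r_0)\subseteq\Sigma_0$. The nonzero measure $\|\vfd_{U(x_i,r_0)}\|$ has no atoms, so we can also pick
\[ p_i\in\Phi(X\cap U(x_i,r_0))\setminus\{\Phi(x_1),\dots,\Phi(x_k)\}. \]
For $\delta<\min\{r_0,\eta\}$, choose Jordan curves $\gamma_i\subset U(x_i,\delta)$ violating the definition of tameness.

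Any disc bounded by some $\gamma_i$ is large. By Lemma \ref{curves}, there is therefore an annulus $A$ which is not large, is bounded by two curves $\gamma_a,\gamma_b$ and contains a third curve $\gamma_c$. It then contains $U(x_c,r_0)$.

Let $F:=\{\Phi(x_a),\Phi(x_b)\}$. The connected set $\Phi(\bar A)$ meets both balls of radius $2\eta$ centered on $F$ and lies in their union. Hence $f_F$ is a barrier on $\Phi(\bar A)\setminus F$, and Lemma \ref{mp} gives $f_F(p_c)\le\max_{\Phi(\de A)}f_F$. As $\delta\to0$, the right-hand side tends to $-\infty$, while the left-hand side takes finitely many real values. This is a contradiction.
\end{proof}

\section{Regularity inside a flat square}\label{flat}

We write the points of $\R^q$ as $(z,y)\in\R^2\times\R^{q-2}$, and we also write $\Phi(x)=(z(x),y(x))$. Discs in $\R^2$ are denoted by $D_s(\zeta)$, with $D_s:=D_s(0)$.

\begin{definition}[flat square]
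An \emph{$\eps$-square} is an open disc $Q\Subset\Sigma$, bounded by a Jordan curve, such that:
\begin{itemize}
\item $\de Q$ consists of four consecutive arcs, which $z$ maps into the $\eps$-neighborhoods of four consecutive sides of $[-1,1]^2$;
\item $z\in[-2,2]^2$ and $|y|\le\eps$ on $X\cap Q$.
\end{itemize}
We also require that $h\le\eps^2$.
\end{definition}

\begin{thm}[regularity in a flat square]\label{epsreg}
There is $\eps_0=\eps_0(q)>0$ with the following property. If $Q$ is an $\eps$-square with $\eps\le\eps_0$, then every $x\in X\cap Q$ with $|z(x)|<1/8$ is regular.
\end{thm}

\subsection{Subharmonic envelopes}

\begin{lemma}[the upper envelope is subharmonic]\label{subh}
Let $O\subseteq\R^2$ be open and connected, let $\xi\in\R^{q-2}$ be a unit vector and let $c\in[-\infty,\infty)$. Let $L_n:\R^2\to\R^{q-2}$ be affine, and assume that $\nabla L_n\to0$, $\eps_n\to0$ and $h_n/\eps_n\to0$. Put $v_n(z,y):=(y-L_n(z))/\eps_n$.

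Let $\cZ_n$ be the support of a varifold with mean curvature at most $h_n$ in the open set $\{z\in O,\ \xi\cdot v_n>c\}$, and assume that $|v_n|\le1$ on $\cZ_n$. For $\zeta\in O$, let $u(\zeta)$ be the supremum of $c$ and of all limits of $\xi\cdot v_n(p_n)$ along subsequences with $p_n\in\cZ_n$ and $z(p_n)\to\zeta$. Then $u$ is subharmonic or identically $-\infty$.
\end{lemma}

\begin{proof}
The function $u$ is upper semicontinuous. So it suffices to exclude that $u+\psi$ has a finite strict local maximum at a point $\zeta$, with $\psi$ smooth and $\Delta\psi(\zeta)>0$. Since $u\ge c$ and $\psi$ has no local maximum at $\zeta$, we would have $u(\zeta)>c$. Choose a small closed disc $\bar D$ around $\zeta$ on which $\Delta\psi>0$, and then $\sigma>0$, such that
\[ (u+\psi)(\zeta)>\sigma+\max\Big\{\max_{\de D}(u+\psi),\ c+\max_{\bar D}\psi\Big\}. \]
We maximize $f_n:=\psi(z)+\xi\cdot v_n+\sigma|v_n|^2$ on the closure of $\cZ_n\cap\{z\in\bar D\}$. Along a subsequence, the maximum is attained at a point of $\cZ_n$ with $z\in D$. At this point $h_n|\nabla f_n|\le Ch_n/\eps_n\to0$. On the other hand,
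\[ \tr_SD^2f_n=\tr_SD^2(\psi\circ z)+2\sigma\eps_n^{-2}\big|D(y-L_n(z))|_S\big|^2. \]
If $S$ is close to $\R^2\times\{0\}$, the first term has a positive lower bound. For the remaining planes, the second term tends to $\infty$ uniformly. So $f_n$ is eventually a barrier at its maximum point, contradicting Lemma \ref{mp}.
\end{proof}

\begin{corollary}[flat supports have no holes]\label{holes}
There is $\eps_1=\eps_1(q)\in(0,1/10)$ with the following properties.
\begin{itemize}
\item[(i)] Let $\cZ$ be the support of a varifold with mean curvature at most $\eps_1/s$ in $D_s(\zeta)\times\R^{q-2}$. Assume that $\zeta\in z(\cZ)$ and $\diam y(\cZ)\le\eps_1s$. Then $z(\cZ)$ meets every disc of radius $s/100$ contained in $D_s(\zeta)$.
\item[(ii)] Let $\cZ\ne\emptyset$ be the support of a varifold with bounded mean curvature in $O\times\R^{q-2}$, with $O$ open and connected. If $\cZ$ lies in the graph of an $\frac{\eps_1}{2}$-Lipschitz map, then $z(\cZ)=O$.
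\end{itemize}
\end{corollary}

\begin{proof}
Suppose that (i) fails for each $\eps_1=1/n$. We rescale to $D_s(\zeta)=D_1$ and apply Lemma \ref{subh} with constant maps $L_n$, $\eps_n=n^{-1/2}$ and $c=-\infty$. Along a subsequence, we obtain a subharmonic function which is finite at $0$ and equals $-\infty$ on a disc. This is impossible.

In (ii), the set $z(\cZ)$ is closed in $O$. If it is not all of $O$, some open disc in its complement has a boundary point $\zeta\in z(\cZ)$. This contradicts (i) for small $s$.
\end{proof}

\subsection{A crossing lemma}

Given $z_*\in\R^2$ and $\rho>0$, the \emph{cross} of center $z_*$ and size $\rho$ is the pair of rectangles
\[ P_1:=z_*+(-4\rho,4\rho)\times(-\rho,\rho),\qquad P_2:=z_*+(-\rho,\rho)\times(-4\rho,4\rho). \]
The two \emph{ends} of $P_i$ are its subsets where $\pm(z-z_*)_i>3\rho$.

\begin{lemma}[crossing]\label{cross}
Let $\eps_2:=\eps_1/20$ and let $Q$ be an $\eps$-square with $\eps\le\eps_2$. Consider a cross with $|z_*|\le1/4$, and assume that
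\begin{equation}\label{osc}
\diam y\big(X\cap Q\cap z^{-1}(D_t(z_*))\big)\le\eps_2t\qquad\text{for all }t\ge\rho.
\end{equation}
For $i=1,2$, let $W_i\subseteq Q\cap z^{-1}(P_i)$ be open and connected, and assume that $z(X\cap W_i)$ meets both ends of $P_i$. Then $W_1\cap W_2\ne\emptyset$.
\end{lemma}

\begin{proof}
Write $\zeta:=z-z_*$ and consider the truncated sectors
\[ \Lambda:=\{\zeta_1>3\rho,\ |\zeta_2|<\zeta_1/3\},\qquad\Lambda':=\{\zeta_1>2\rho,\ |\zeta_2|<\zeta_1/2\}. \]
There is a point $x_0\in X\cap W_1$ over $\Lambda$. Given $x_j\in X\cap Q$ over $\Lambda$, put $s:=\zeta_1(x_j)/10<1$. Let $U_j$ be the component of $z^{-1}(D_s(z(x_j)))$ containing $x_j$. It lies over $\Lambda'$.

If $U_j\subseteq Q$, then Corollary \ref{holes}(i) applies to $\vfd_{U_j}$, by \eqref{osc} with $t=20s$. It gives $x_{j+1}\in X\cap U_j$ with
\[ |z(x_{j+1})-z(x_j)-(s/2,0)|<s/100. \]
This point is again over $\Lambda$. Since $\zeta_1(x_j)$ grows geometrically, some $U_j$ must meet $\de Q$. We obtain a path in $\bar Q$, lying over $\Lambda'$, from $W_1$ to $\de Q$. It ends on the right arc of $\de Q$, because $\Lambda'$ misses the $\eps$-neighborhoods of the other three sides.

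We repeat the construction in the other three directions. This yields a path through $W_1$ joining the left and right arcs, and a path through $W_2$ joining the bottom and top arcs. Two such paths in the closed disc $\bar Q$ must meet. The four rotated copies of $\Lambda'$ are disjoint, the horizontal ones miss $P_2$ and the vertical ones miss $P_1$. Hence the paths meet in $W_1\cap W_2$.
\end{proof}

\subsection{Improvement of flatness}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Let $x_0\in X\cap Q$ with $z_0:=z(x_0)\in D_{1/8}$. Put $r_k:=\tau^k/8$, where $\tau=\tau(q)\in(0,1/4)$ is chosen in Step 2. We claim that, if $\eps$ is small, there are affine maps $L_k$, with $L_0=0$, such that
\begin{equation}\label{decay}
\begin{gathered}
|y-L_k(z)|\le\eps\tau^{7k/4}\quad\text{on }X\cap Q\cap z^{-1}(D_{r_k}(z_0)),\\
|\nabla L_k-\nabla L_{k-1}|\le C_0\,\eps\tau^{3(k-1)/4}\quad\text{if }k\ge1.
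\end{gathered}
\end{equation}
Here $C_0$ is a large dimensional constant.

If the claim fails, there are $\eps_n$-squares with $\eps_n\to0$, for varying triples, in which the construction succeeds up to $k=k_n$ and cannot be continued. We dilate so that $D_{r_k}(z_0)$ becomes $D_1$. Then the bound in \eqref{decay} becomes $\eps_n':=8\eps_n\tau^{3k/4}$, the mean curvature is $o(\eps_n')$ and $\nabla L_k\to0$. So Lemma \ref{subh} applies with $v_n:=(y-L_k(z))/\eps_n'$.

Along a subsequence, the images of $X\cap Q\cap z^{-1}(D_1)$ under $(z,v_n)$ converge locally in the Hausdorff sense to a relatively closed set $\cZ\subseteq D_1\times\{|v|\le1\}$. The functions
\[ u_\xi(\zeta):=\sup\{\xi\cdot v:(\zeta,v)\in\cZ\} \]
are subharmonic and finite at $0$. Hence they are finite on a dense set, and $\cZ$ projects onto $D_1$.

\emph{Step 1: $\cZ$ is a graph.} Otherwise there are $\zeta_*\in D_1$ and $\xi$ such that
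\[ a:=u_\xi(\zeta_*)>b:=-u_{-\xi}(\zeta_*). \]
Let $c:=(a+b)/2$. Given $\delta>0$, choose a cross $(P_1,P_2)$ in $D_1$, centered at $\zeta_*$, on which $u_\xi\le a+\delta$ and $u_{-\xi}\le-b+\delta$.

Take points of $X\cap Q$ at which $(z,v_n)\to(\zeta_*,v)$, with $\xi\cdot v=a$. Let $W_{1,n}$ be the component of $Q\cap\{z\in P_1,\ \xi\cdot v_n>c\}$ containing the $n$-th point. Lemma \ref{subh}, applied to $\vfd_{W_{1,n}}$, gives a subharmonic function $u\le a+\delta$ on $P_1$ with $u(\zeta_*)=a$.

The function $a+\delta-u$ is nonnegative and superharmonic, and equals $\delta$ at the center. Comparing it with the harmonic measure of a closed disc in an end, we see that its infimum over each end is at most $C\delta$, with $C$ absolute. For small $\delta$, we thus have $u>c$ somewhere in each end. Along a subsequence, $z(X\cap W_{1,n})$ therefore meets both ends of $P_1$. (We first pass to a subsequence along which the images of $X\cap W_{1,n}$ converge, so that the same indices serve for both ends.)

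In the same way we find a component $W_{2,n}$ of $Q\cap\{z\in P_2,\ \xi\cdot v_n<c\}$ such that $z(X\cap W_{2,n})$ meets both ends of $P_2$. The sets $W_{1,n}$ and $W_{2,n}$ are disjoint.

In the original scale, the estimates \eqref{decay} up to $k$ show that the oscillation of $y$ on $X\cap Q$ over $D_t(z_0)$ is at most $C\eps_nt$, for all $t\ge r_k$. The cross is centered in $D_{r_k}(z_0)$ and its size is a fixed multiple of $r_k$. So \eqref{osc} holds for large $n$, and Lemma \ref{cross} gives a contradiction.

\emph{Step 2: proof of the claim.} By Step 1, $\cZ$ is the graph of a map $v$ with $|v|\le1$, and $\xi\cdot v$ is subharmonic for every $\xi$. Thus $v$ is harmonic. Its first order Taylor polynomial $\ell$ at $0$ satisfies $|\nabla\ell|\le C$ and $|v-\ell|\le C\tau^2$ on $\bar D_\tau$. We choose $\tau$ so that $C\tau^2<\tau^{7/4}$. For large $n$, the map $L_k+\eps_n'\ell$, scaled back, is then an admissible $L_{k+1}$. This contradiction proves the claim.

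\emph{Step 3: the support is a single sheet.} By \eqref{decay}, for each $x_0$ as above there is a linear map $A_{x_0}$, with $|A_{x_0}|\le C\eps$, such that
\[ |y(x)-y(x_0)-A_{x_0}(z(x)-z_0)|\le C\eps|z(x)-z_0|^{7/4}\qquad\text{for all }x\in X\cap Q. \]
Let $U:=Q\cap z^{-1}(D_{1/8})$. This estimate and Corollary \ref{holes}(ii) show that $\cS:=\Phi(X\cap U)$ is the graph of a $C^{1,3/4}$ map on all of $D_{1/8}$, with Lipschitz constant at most $C\eps$.

Suppose that $x_1,x_2\in X\cap U$ have the same image but different classes. Take $r$ such that $U(x_1,r)$ and $U(x_2,r)$ are disjoint subsets of $U$. Take a cross centered at $z(x_1)$, of size much smaller than $r$, and let $W_i$ be the component of $U(x_i,r)\cap z^{-1}(P_i)$ containing $x_i$.

The support of $\vfd_{W_i}$ lies in $\cS$, so it stays away from $\de B_r(\Phi(x_i))$. Thus $\vfd_{W_i}$ has bounded mean curvature in the whole cylinder over $P_i$, and Corollary \ref{holes}(ii) gives $z(X\cap W_i)=P_i$. This contradicts Lemma \ref{cross}. Hence $\Phi:[X\cap U]\to\cS$ is a proper continuous bijection, and so a homeomorphism.

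\emph{Step 4: the density is constant.} Let $\vfd:=\vfd_U$ and let $\theta(p)$ be its density at $p\in\cS$. Since $\mathcal H^2(\cS)<\infty$, the set $\{\theta=0\}$ is $\|\vfd\|$-negligible. So $\vfd$ is rectifiable, and its planes are the tangent planes of $\cS$.

Fix $p$ in a compact part of $\cS$ and a small $r$. Let $T$ be the affine tangent plane of $\cS$ at $p$ and let $\Pi$ be the orthogonal projection onto $T$. Consider $\varphi\in C^\infty_c(T\cap B_{3r}(p))$ with zero integral and $|\varphi|+r|\nabla\varphi|\le Cr^{-2}$. We can write $\varphi=\dv Z$, where $Z$ is a vector field on $T$ supported in $B_{6r}(p)$, with $|Z|+r|\nabla Z|\le C/r$. On $\cS$ we have
\[ |\dv_S(Z\circ\Pi)-\varphi\circ\Pi|\le Cr^{-2}|S-T_p\cS|^2\le Cr^{-1/2}. \]
Also $|H\cdot(Z\circ\Pi)|\le C$, because $H$ is normal to $\M$ and $Z$ takes values in $T_p\M$. So \eqref{stat} gives
\begin{equation}\label{avg}
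\Big|\int\varphi\circ\Pi\,d\|\vfd\|\Big|\le Cr^{3/2}.
\end{equation}
Fix $\chi\in C^\infty_c([0,1))$ with $\int_{\R^2}\chi(|\zeta|^2)\,d\zeta=1$, and put
\[ I(p,r):=r^{-2}\int\chi(|a-p|^2/r^2)\,d\|\vfd\|(a). \]
Then $I(p,r)\to\theta(p)$ as $r\to0$. For $a,p'\in\cS\cap B_{4r}(p)$ we have $|a-p'|^2=|\Pi a-\Pi p'|^2+O(r^{7/2})$. Applying \eqref{avg} to a difference of two kernels, we find
\[ |I(p,r)-I(p',r')|\le Cr^{3/2}\qquad\text{if }p'\in\cS,\ |p-p'|\le r,\ r/2\le r'\le r. \]
Summing over dyadic scales gives $|\theta(p)-\theta(p')|\le C|p-p'|^{3/2}$, so $\theta$ is a positive constant. Therefore $\cS$ is a stationary $C^{1,3/4}$ surface in $\M$. It is smooth by elliptic regularity.
\end{proof}

\section{Blow-up at two points of the same density}\label{blow}

This section proves the following result.

\begin{thm}[regularity at points of positive density]\label{posreg}
Only countably many classes with $\Theta>0$ are not regular.
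\end{thm}

The graph of $\Theta$ in the separable space $Y\times\R$ has countably many isolated points. In view of Lemma \ref{tame}, it suffices to show that a tame point $x$ with $\theta:=\Theta(x)>0$ is regular, provided that there are points $x_n$ with
\[ 0<d(x,x_n)\to0,\qquad\Theta(x_n)\to\theta. \]
We fix these data and assume that $\Phi(x)=0$. Put $s_n:=d(x,x_n)^{1/2}$ and $U_n:=U(x,s_n)$. Then $\mu(U_n)=(\theta+o(1))\pi s_n^2$.

If $\Phi(x_n)=0$, the density of $\vfd_{U_n}$ at $0$ is at least $\Theta(x)+\Theta(x_n)$. By monotonicity this is impossible for large $n$. So $r_n:=|\Phi(x_n)|$ is positive, and $r_n=o(s_n)$. Let $\Phi_n:=\Phi/r_n$ and let $\mu_n$ be the restriction of $r_n^{-2}\mu$ to $U_n$. Along a subsequence, $\Phi_n(x_n)$ tends to a unit vector $e$, and the dilations of $\vfd_{U_n}$ by $1/r_n$ converge to a stationary varifold $\cone$ in $\R^q$.

We say that a sequence of Borel sets $E_n\subseteq\Sigma$ is \emph{full at} $p\in\R^q$ if
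\[ \mu_n(\Phi_n^{-1}(B)\setminus E_n)\to0\qquad\text{for some open ball }B\ni p. \]
The constant sequence $X$ is full at every point. A finite intersection of sequences full at $p$ is full at $p$. If $(E_n)$ is full at a point of $\spt\|\cone\|$, then $E_n\ne\emptyset$ for large $n$.

By a \emph{page} we mean an open half-plane bounded by the axis $\R e$.

\begin{lemma}[structure of the limit]\label{book}
The following statements hold.
\begin{itemize}
\item[(i)] For every $t>0$, the sequence $U(x,tr_n)$ is full at each point of $B_t(0)$, and $U(x_n,tr_n)$ is full at each point of $B_t(e)$.
\item[(ii)] Let $B$ be a ball disjoint from the axis and let $\cone'\le\cone$ be stationary in $B$. Then the support of $\|\cone'\|$ in $B$ is a union of intersections of pages with $B$.
\item[(iii)] Either $\cone$ is a multiple of a plane containing the axis, or its support contains at least three pages.
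\end{itemize}
\end{lemma}

\begin{proof}
Monotonicity gives $\|\cone\|(B_t(0))\le\theta\pi t^2$ for all $t$. Applying monotonicity to $\cone$ and letting the radius tend to $\infty$, we get the same bound for balls centered at $e$. The sets in (i) eventually lie in $U_n$, and by \eqref{mono} each has $\mu_n$-measure at least $\theta\pi t^2-o(1)$. This proves (i).

It also shows that the mass ratios of $\cone$ at $0$ and at $e$ are constant. Hence $p\in S$ and $p-e\in S$ for $\cone$-a.e.\ $(p,S)$. Off the axis this says that $S$ is spanned by $e$ and $\nu(p):=p^\perp/|p^\perp|$, where $p^\perp$ is the component of $p$ orthogonal to $e$.

The fields $e$ and $\nu$ are constant on each page. Testing the stationarity of $\cone'$ with $\varphi e$ and $\varphi\nu$, we obtain
\[ \int e\cdot\nabla\varphi\,d\|\cone'\|=\int\nu\cdot\nabla\varphi\,d\|\cone'\|=0\qquad\text{for all }\varphi\in C^\infty_c(B). \]
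So $\|\cone'\|$ is invariant under the local flows of $e$ and $\nu$, which gives (ii).

The axis is $\|\cone\|$-negligible by monotonicity. By (ii), the rest of the support is a union of pages. If there are at most two, each has constant multiplicity. Stationarity along the axis then forces two opposite pages with the same multiplicity. This proves (iii).
\end{proof}

A \emph{$\delta$-lift} of a path $c:[0,1]\to\R^q$ is a path $\gamma:[0,1]\to U_n$ with $|\Phi_n\circ\gamma-c|<\delta$.

\begin{lemma}[lifting of paths]\label{lift}
Let $c$ be a path in a page or, if $\cone$ is a multiple of a plane, any path in that plane. Let $(E_n)$ be full at $c(0)$ and let $\delta>0$. Then the sets of endpoints of $\delta$-lifts of $c$ starting in $E_n$ form a sequence which is full at $c(1)$.
\end{lemma}

\begin{proof}
After subdividing $c$, we can assume that it lies in a ball $B$ of diameter less than $\delta$. If $\cone$ is not planar, we can also assume that $B$ misses the axis.

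Let $W_n$ be the union of the components of $U_n\cap\Phi_n^{-1}(B)$ which do not meet $E_n$. Every other point of $U_n\cap\Phi_n^{-1}(B)$ is the endpoint of a $\delta$-lift starting in $E_n$. Any subsequential limit $\cone'$ of the dilations of $\vfd_{W_n}$ is stationary in $B$ and satisfies $\cone'\le\cone$. Moreover, it vanishes on a fixed neighborhood of $c(0)$. By Lemma \ref{book}(ii), or by the constancy theorem in the planar case, it vanishes on a fixed neighborhood of $c(1)$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{posreg}]
\emph{Step 1: lifting three arcs.} We construct a graph $G=c_1\cup c_2\cup c_3\subset\R^q$, made of three arcs meeting only at their two common endpoints, with a marked interior point $p_j\in c_j$. We also construct continuous maps $g_n:G\to U_n$ such that
\begin{equation}\label{theta}
\Phi_n\circ g_n\to\mathrm{id}\text{ uniformly on }G,\qquad g_n(p_j)\in X.
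\end{equation}
By a diagonal argument, it is enough to achieve an error at most $2\delta$ for large $n$, for each small $\delta>0$.

Suppose first that $\spt\|\cone\|$ contains three pages, with distinct unit directions $\nu_j\perp e$. Put
\[ p_j:=e/2+\nu_j,\qquad c_j:=[e,p_j]\cup[p_j,0]. \]
We remove from $c_j$ two end segments of length $\delta/2$ and apply Lemmas \ref{book}(i) and \ref{lift}. For large $n$, the remaining path has a $\delta$-lift which starts in $U(x_n,\delta r_n)$, lies in $X$ at the parameter $p_j$ and ends in $U(x,\delta r_n)$. Inside these two connected sets we join its ends to $x_n$ and to $x$. This defines $g_n$.

Suppose now that $\cone$ is planar. In its plane, take the square with opposite vertices $e,-e$, and call its other vertices $p_1,p_2$. Put $p_3:=0$ and
\[ c_j:=[e,p_j]\cup[p_j,-e]. \]
Thus $c_1\cup c_2$ is the boundary of the square and $c_3$ is a diagonal. Consider the $\delta$-lifts of $c_j$ which start in $U(x_n,\delta r_n)$ and, at the parameter $p_j$, lie in $X$ (for $j=1,2$) or in $U(x,\delta r_n)$ (for $j=3$). For each $j$, their endpoints form a sequence full at $-e$. So, for large $n$, we can choose three such lifts with a common endpoint. We join their initial points to $x_n$ and add to the third a detour inside $U(x,\delta r_n)$. This defines $g_n$, and in this case $g_n(p_3)=x$.

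\emph{Step 2: making the lift injective.} Cut $G$ into short closed connected pieces, alternately labeled as vertices and edges, so that each triple point is interior to a vertex piece. For large $n$, disjoint pieces have disjoint images under $g_n$, so Lemma \ref{graphs} applies to these images. Letting the size of the pieces tend slowly to $0$, we obtain embeddings $g_n':G\to U_n$ with piecewise linear image and
\[ \max_Gd(g_n,g_n')=o(r_n). \]

\emph{Step 3: one arc lies between the other two.} Since $x$ is tame, for large $n$ and $\{j,k,l\}=\{1,2,3\}$ the Jordan curve $g_n'(c_k\cup c_l)$ bounds a disc $\Delta_{j,n}$ whose closure has image in $B_{1/h}(0)$.

For some $j$, this disc contains the interior of the arc $g_n'(c_j)$. Otherwise the three discs would be distinct components of $\Sigma\setminus g_n'(G)$. Together with $g_n'(G)$ they would form a sphere, necessarily equal to $\Sigma$. Then $\Phi(\Sigma)\subseteq B_{1/h}(0)$, which was excluded after \eqref{hull}.

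Along a subsequence, $j$ is independent of $n$. The points $g_n(p_j)$ and $g_n'(p_j)$ are joined by a path whose image has diameter $o(r_n)$. This path eventually misses $\de\Delta_{j,n}$, so $g_n(p_j)\in X\cap\Delta_{j,n}$. By \eqref{hull},
\begin{equation}\label{inhull}
\Phi_n(X\cap\Delta_{j,n})\text{ lies within distance }o(1)\text{ of the convex hull of }c_k\cup c_l.
\end{equation}
In particular, $p_j$ belongs to this convex hull.

\emph{Step 4: conclusion.} In the case of three pages, projecting onto $e^\perp$ shows that $\nu_j$ lies in the convex hull of $0,\nu_k,\nu_l$. This is false for distinct unit vectors.

Hence $\cone$ is planar, and the only possibility is $j=3$. Thus $x=g_n(p_3)\in\Delta_{3,n}$. The boundary of this disc consists of four arcs which $\Phi_n$ maps close to the four sides of the square. By \eqref{inhull} and $hr_n\to0$, for large $n$ a similarity of $\R^q$ turns $\Delta_{3,n}$ into an $\eps_0$-square with $z(x)=0$. Theorem \ref{epsreg} shows that $x$ is regular.
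\end{proof}

\section{Regularity in the general case}\label{general}

\subsection{Existence of points of positive density}

We must still exclude diffuse varifolds, about which Theorem \ref{posreg} says nothing. The idea is that a varifold with zero density can be cut along rectifiable curves without losing stationarity. We first allow rough test functions on the domain.

\begin{lemma}[test functions on the domain]\label{test}
Let $U:=U(x,r)$ and $Z\in C^\infty_c(B_r(\Phi(x)),\R^q)$. There is a constant $C$ such that the following holds for all small $\delta>0$. Let $\varphi$ and $w\ge0$ be bounded Borel functions on $X\cap U$. Assume that
\[ |\varphi(x')-\varphi(x'')|\le\delta\,w(x') \]
whenever $x',x''\in X$ lie in a connected open set $W\subseteq U$ with $\diam\Phi(W)<\delta$. Then
\[ \Big|\int_U\varphi\,(\dv_SZ+H\cdot Z)\,dV\Big|\le C\int_Uw\,d\mu. \]
\end{lemma}

\begin{proof}
Take a partition of unity $(\chi_i)$ near $\spt Z$, subordinate to balls $B_i\subseteq B_r(\Phi(x))$ of radius $\delta/3$ with bounded overlap, such that $|\nabla\chi_i|\le C/\delta$. Let $W$ be a component of $U\cap\Phi^{-1}(B_i)$ containing a point $x_W\in X$. The function $\dv_S(\chi_iZ)+H\cdot\chi_iZ$ is bounded by $C/\delta$ and has zero integral over $W$. When integrating it against $\varphi$, we may thus subtract $\varphi(x_W)$, which gives the bound $C\int_Ww\,d\mu$. We conclude by summing over $W$ and $i$.
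\end{proof}

Call a compact set $K\subseteq\Sigma$ \emph{thin} if $\mu(\{d(\cdot,K)<\delta\})=o(\delta)$ as $\delta\to0$. Finite unions of thin sets are thin. Taking $\varphi=\uno_\omega$ and $w=\delta^{-1}\uno_{\{d(\cdot,K)<\delta\}}$ in Lemma \ref{test}, we obtain the following.

\begin{corollary}[cutting along thin sets]\label{cut}
If $K$ is thin and $\omega$ is a component of $U(x,r)\setminus K$, then $\vfd_\omega$ satisfies \eqref{stat} in $B_r(\Phi(x))$.
\end{corollary}

\begin{lemma}[short arcs avoiding a thin set]\label{arcs}
Let $x_0\in X$ with $\Phi(x_0)=0$, and let $U:=U(x_0,3r)$ with $2rh\le1$. There is $L<\infty$ such that, for every thin set $K$, the set $[X\cap U]\setminus[K]$ contains an arc of length at most $L$ from $\{|\Phi|\le r\}$ to $\{|\Phi|\ge2r\}$.
\end{lemma}

\begin{proof}
Let $w\ge1$ be bounded and Lipschitz with respect to $d$. A \emph{$\delta$-chain} is a finite sequence of points $a_i\in X\cap U$ with $d(a_i,a_{i+1})<\delta$. Its cost is $\sum_iw(a_i)\,d(a_i,a_{i+1})$. Let $\psi(x)\in[0,\infty]$ be the infimum of the costs of $\delta$-chains from $\{|\Phi|\le r\}$ to $x$.

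Suppose that $\psi\ge\lambda$ on $\{|\Phi|\ge2r\}$, with $0<\lambda<\infty$. For small $\delta$, the function $\varphi:=(\lambda-\psi)_+$ satisfies the hypothesis of Lemma \ref{test} with $2w$ in place of $w$. Take $Z$ with $Z(p)=p$ on $B_{2r}(0)$, so that $\dv_SZ+H\cdot Z\ge1$ there. We get
\[ \lambda\,\mu(U(x_0,r))\le 2C\int_Uw\,d\mu. \]
So, for all small $\delta$, some $\delta$-chain from $\{|\Phi|\le r\}$ to $\{|\Phi|\ge2r\}$ has cost at most $C'\int_Uw\,d\mu$. The constant $C'$ is independent of $w$ and $\delta$.

Since $K$ is thin, we can choose $\delta_k\to0$ such that the functions
\[ w_k:=\delta_k^{-1}\big(2-d(\cdot,K)/\delta_k\big)_+ \]
satisfy $\int w_k\,d\mu\le2^{-k}$. We apply the above with $w=1+w_1+\dots+w_m$, letting $m\to\infty$ and $\delta\to0$. We stop each chain when it first reaches $\{|\Phi|\ge2r\}$ and parametrize it by length.

By the Arzel\`a--Ascoli argument, a subsequence converges to a $1$-Lipschitz path $\gamma:[0,\ell]\to[X\cap U]$ joining the two sets, with
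\[ \int_0^\ell\Big(1+\sum_kw_k(\gamma(t))\Big)dt\le L:=C'(\mu(U)+1). \]
If $\gamma$ met $[K]$, every $k$ with $\delta_k<r/2$ would contribute at least $1$ to the integral. So $\gamma$ avoids $[K]$, and its image contains the required arc.
\end{proof}

\begin{thm}[the varifold is not diffuse]\label{notdiffuse}
If $V\neq0$, then uncountably many classes have $\Theta>0$.
\end{thm}

\begin{proof}
Assume the contrary, and fix $x_0,r,L$ as in Lemma \ref{arcs}.

\emph{Step 1: infinitely many disjoint thin arcs.} Let $\gamma:[0,\ell]\to Y$ be an arc parametrized by length, and let $\Gamma\subset\Sigma$ be its preimage. For small $\delta$, Fubini's theorem gives
\[ \frac{\mu(\{d(\cdot,\Gamma)<\delta\})}{\delta}\le\int_0^\ell\frac{\mu(U(\gamma(t),2\delta))}{\delta^2}\,dt. \]
The integrand is bounded and tends to $4\pi\Theta(\gamma(t))$, which vanishes for a.e.\ $t$. So $\Gamma$ is thin.

Repeated use of Lemma \ref{arcs} now gives pairwise disjoint arcs $\gamma_1,\gamma_2,\dots$ as in its statement. Their preimages $\Gamma_n\subseteq X$ are compact, connected and thin. Along a subsequence, and after reparametrization, the paths $\Phi\circ\gamma_n$ converge uniformly to a Lipschitz path. Let $\Gamma_\infty\subset\R^q$ be its image.

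Passing to a further subsequence, we find two closed discs $\Delta_0,\Delta_1\subset\Sigma$ which meet every $\Gamma_n$, with $|\Phi|<5r/4$ on $\Delta_0$ and $|\Phi|>7r/4$ on $\Delta_1$. Since $\Gamma_n$ is a continuum, it contains a continuum $\Gamma_n'$ which meets both circles $\de\Delta_i$ and avoids the interiors of the discs. Choose $x_n\in\Gamma_n'$ with $|\Phi(x_n)|=3r/2$. We can assume that $x_n\to x$, and we put $p:=\Phi(x)\in\Gamma_\infty$.

\emph{Step 2: leaving the limit curve.} Almost every level set of a Lipschitz function on a compact interval is finite. So there is $s<r/8$ such that the nonempty set $F:=\Gamma_\infty\cap\de B_s(p)$ is finite. With $f_F$ as in \eqref{logbar}, the compact set
\[ T:=\de B_s(p)\cap\{f_F\ge f_F(p)-1\} \]
is disjoint from $\Gamma_\infty$. We cover $\overline{U(x,2s)}\cap\Phi^{-1}(T)$ by finitely many small open discs $O_1,\dots,O_m\subset\Sigma$. After discarding finitely many $n$, we can assume that these discs miss $\Delta_0$, $\Delta_1$ and all the $\Gamma_n$. We can also assume that $x_n\in U(x,s)$ and $f_F(\Phi(x_n))\ge f_F(p)-1$.

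Let $J$ be any finite set of indices. For $n\in J$, let $\omega_n$ be the component of
\[ U(x,2s)\setminus\bigcup_{j\in J\setminus\{n\}}\Gamma_j \]
containing $x_n$. By Corollary \ref{cut}, $\vfd_{\omega_n}$ has mean curvature at most $h$ in $B_{2s}(p)$. Its support contains $\Phi(x_n)$, because $\omega_n\supseteq U(x_n,t)$ for small $t$. We maximize $f_F$ on the part of this support in $\bar B_s(p)$. By Lemma \ref{mp}, the maximum point lies in $T$. Hence $\omega_n$ meets one of the discs $O_i$.

\emph{Step 3: contradiction.} For at least $|J|/m$ indices $n\in J$ we find the same disc $O_i$. Each of the corresponding continua $\Gamma_n'$ is joined to the center of $O_i$ by a path which avoids $\Delta_0$, $\Delta_1$ and the other ones. All these sets lie in a compact subsurface independent of $J$. For large $|J|$ this contradicts Lemma \ref{three}.
\end{proof}

\subsection{Decomposition into sheets}

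We call \emph{sheets} the preimages $R_i\subseteq R$ of the connected components of the surface $[R]$. On each sheet, $\Theta$ equals a constant $\theta_i>0$.

We will use the following standard cut-off functions. If $F\subset\R^q\setminus\Phi(\de\omega)$ is compact and countable, there are smooth functions $\chi_k:\R^q\to[0,1]$, vanishing near $F$, with
\begin{equation}\label{cutoff}
\int\big(|1-\chi_k|^2+|\nabla\chi_k|^2\big)\,d\|\vfd_\omega\|\to0.
\end{equation}
For a single point one takes logarithmic cut-offs, since the mass of small balls grows at most quadratically. In general, one chooses such a function for each point of $F$, with summably small errors in norm, and multiplies finitely many of them.

\begin{proposition}[the sheets carry all the mass]\label{sheets}
For each sheet, the closed set $E_i:=\bar R_i\setminus R_i$ meets only countably many classes. The part $V_i$ of $V$ over $R_i$ satisfies Definition \ref{def}, and $V=\sum_iV_i$.
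\end{proposition}

\begin{proof}
The points of $E_i$ are not regular, and they have $\Theta\ge\theta_i$ by upper semicontinuity. So the first assertion follows from Theorem \ref{posreg}.

Let $\omega\Subset\Sigma$ be open. Away from $\Phi(\de\omega)$ and from the compact countable set $\Phi(E_i\cap\bar\omega)$, the varifold induced by $V_i$ on $\omega$ is $\theta_i$ times a proper minimal immersion. Hence it is stationary there. Multiplying a test field by the functions in \eqref{cutoff} removes the countable set. So $V_i$ satisfies Definition \ref{def}.

The same then holds for $V':=V-\sum_iV_i$. Its density vanishes on $R$ and is at most $\Theta$. If $V'\ne0$, Theorem \ref{notdiffuse} applied to $V'$ gives uncountably many classes outside $R$ with $\Theta>0$. This contradicts Theorem \ref{posreg}.
\end{proof}

Recall that a nonconstant conformal harmonic map on a connected Riemann surface is a branched minimal immersion and has discrete fibers \cite{gor}.

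\begin{lemma}[removable sets]\label{remov}
Let $O$ be a nonempty open subset of a connected Riemann surface $\Sigma'$, and let $\Psi:O\to\M$ be bounded and harmonic, with finite energy. Assume that there are smooth functions $\eta_k:\Sigma'\to[0,1]$, vanishing near $\Sigma'\setminus O$, such that $\eta_k\to1$ a.e.\ on $O$ and $\int|d\eta_k|^2\to0$. Then $O$ has full measure and $\Psi$ extends to a smooth harmonic map on $\Sigma'$.
\end{lemma}

\begin{proof}
The function $\uno_O=\lim\eta_k$ has zero weak gradient, so $O$ has full measure. The maps $\eta_k\Psi$ converge to $\Psi$ in $W^{1,2}_{loc}(\Sigma')$. Testing the equation with $\eta_k\varphi$, for $\varphi\in C^\infty_c(\Sigma')$, shows that $\Psi$ is weakly harmonic on $\Sigma'$. Weakly harmonic maps on surfaces are smooth by H\'elein's theorem \cite{helein}.
\end{proof}

\begin{thm}[closed domains]\label{closed}
Let $(\Sigma,\Phi,V)$ be a continuously parametrized stationary varifold, with $\Sigma$ closed. Then there are finitely many sheets. Each $[R_i]$ is an open subset of full measure in a closed Riemann surface $\Sigma_i$, and $\Phi|_{[R_i]}$ extends to a branched minimal immersion $\Psi_i:\Sigma_i\to\M$. Denoting by $\vfd(\Psi_i)$ the varifold of $\Psi_i$, we have
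\[ \vfd_\Sigma=\sum_i\theta_i\,\vfd(\Psi_i),\qquad\sum_i\operatorname{genus}(\Sigma_i)\le\operatorname{genus}(\Sigma). \]
\end{thm}

\begin{proof}
\emph{Step 1: finiteness.} Suppose that there are infinitely many sheets. A subsequence of the probability measures $V_i/\mu(R_i)$ converges weakly to a probability measure $V_\infty$. This limit satisfies Definition \ref{def}, because $\uno_\omega(\dv_SZ+H\cdot Z)$ is a continuous function of $(x,S)$ when $Z$ vanishes near $\Phi(\de\omega)$.

Each sheet is relatively open in $X$, so $V_\infty$ is concentrated over $X\setminus R$. Thus $V+V_\infty$ has the same sets $X$ and $R$ as $V$, but it is not concentrated over $R$. This contradicts Proposition \ref{sheets}.

\emph{Step 2: topology.} Let $G$ be a finite simple graph embedded in $[R]$. We cut it into small closed stars around the vertices and closed middle parts of the edges, and apply Lemma \ref{graphs} to the preimages of these pieces. It follows that $G$ embeds in every neighborhood of its preimage in $\Sigma$.

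A M\"obius band contains graphs of arbitrarily large orientable genus \cite{aby,fhrr}, so $[R]$ is orientable. A compact connected subsurface of $[R_i]$ of genus $g_i$ contains the $1$-skeleton of a simplicial triangulation of the closed surface of genus $g_i$. By Euler's formula, this graph does not embed in a surface of lower genus. Graphs coming from different sheets embed in disjoint subsurfaces of $\Sigma$. Hence $\sum_ig_i\le\operatorname{genus}(\Sigma)$.

\emph{Step 3: compactification.} With the metric induced by $\Phi$, the surface $[R_i]$ is a Riemann surface of finite genus. It is therefore a domain in a closed Riemann surface $\Sigma_i$ of the same genus \cite{bochner}. On $[R_i]$ the map $\Phi$ is conformal and harmonic, with area $\mu(R_i)/\theta_i<\infty$.

Take $\chi_k$ as in \eqref{cutoff}, with $\omega=\Sigma$ and $F=\Phi(E_i)$. The functions $\chi_k\circ\Phi$ have compact support in $[R_i]$, and a subsequence satisfies the hypotheses of Lemma \ref{remov}. This gives $\Psi_i$. The formula for $\vfd_\Sigma$ follows from Proposition \ref{sheets}.
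\end{proof}

\begin{rmk}[converse statement]\label{converse}
If $\M$ is connected, every sum as in Theorem \ref{closed} occurs. Write $\Sigma$ as a connected sum of the surfaces $\Sigma_i$ and of one more surface. Map the punctured $\Sigma_i$ by $\Psi_i$, the extra summand to a point and the connecting cylinders to paths. Let $V$ be induced by $\Psi_i$ and $\theta_i$ on the former pieces, and let it vanish elsewhere. Definition \ref{def} holds, since the images of the punctures are removable by \eqref{cutoff}.
\end{rmk}

\begin{thm}[light parametrizations]\label{light}
Let $(\Sigma,\Phi,V)$ be a continuously parametrized stationary varifold, with $\Phi$ light and $V\ne0$. Then $\Sigma$ has a complex structure for which $\Phi$ is a branched minimal immersion, and $V$ is induced by $\Phi$ with a constant multiplicity.
\end{thm}

\begin{proof}
Here $Y=\Sigma$. By Proposition \ref{sheets} there is a sheet $R_1$, which is open in $\Sigma$ by invariance of domain. Its boundary $E_1$ is closed and countable, so it does not disconnect $\Sigma$. Hence $R_1=\Sigma\setminus E_1$ and $V=V_1$. The induced metric and the orientation define a complex structure on $R_1$.

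Let $E'\subseteq E_1$ be the set of points near which this structure has no extension making $\Phi$ harmonic. Local extensions are compatible, since a homeomorphism which is holomorphic off a closed countable set is holomorphic. If the closed countable set $E'$ is nonempty, it has an isolated point $x$.

We compose $\Phi$ on a small $U(x,r)$ with logarithmic cut-offs at $\Phi(x)$ and extend by $1$. These functions vanish near $x$ and have arbitrarily small Dirichlet energy. So a punctured neighborhood of $x$ is conformally a punctured disc, and the complex structure extends across $x$. By Lemma \ref{remov}, $\Phi$ is harmonic near $x$. This contradiction shows that $E'=\emptyset$.
\end{proof}

\begin{corollary}[constancy theorem for topological surfaces]\label{constancy}
Let $\Omega\subseteq\M$ be open, and let $\cS\subseteq\Omega$ be relatively closed and homeomorphic to a connected surface without boundary. Let $\vfd\ne0$ be a stationary $2$-varifold in $\Omega$ supported in $\cS$. Then $\cS$ is locally the image of an injective branched minimal immersion, and $\vfd$ is a constant multiple of $\cS$.

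If $\M=\R^q$ and $\cS$ is the graph of a continuous map $u$ on a planar domain, then $u$ is real analytic.
\end{corollary}

\begin{proof}
On each open disc in $\cS$, the inclusion and the restriction of $\vfd$ satisfy Definition \ref{def}. We apply Theorem \ref{light} to the discs of positive mass. It shows that the support is open in $\cS$, and the first assertion follows by connectedness.

For a graph, the first two components of a local conformal parametrization form an injective harmonic map into the plane. Its Jacobian does not vanish, by Lewy's theorem \cite{lewy}. So $u$ is analytic.
\end{proof}

\subsection{Weakly conformal parametrizations}

Let $\Sigma$ be a connected Riemann surface and let $\Phi\in W^{1,2}_{loc}(\Sigma,\M)$ be nonconstant and weakly conformal. Let $N:\Sigma\to(0,\infty)$ be measurable, with $N|d\Phi|^2\in L^1_{loc}$. In conformal coordinates we put $\mu:=\frac12N|\nabla\Phi|^2\mathcal L^2$, and we let $V$ be the image of $\mu$ under $x\mapsto(x,\operatorname{im}d\Phi(x))$. The varifolds $\vfd_\omega$ are then those considered in \cite{pr}.

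\begin{proposition}[continuous conformal maps]\label{conformal}
If $(\Sigma,\Phi,V)$ satisfies Definition \ref{def}, then $\Phi$ is smooth and harmonic for the given complex structure, and $N$ is a.e.\ constant.
\end{proposition}

\begin{proof}
If $\mu(U(x,r))=0$, then $\Phi$ is constant on $U(x,r)$. This set then has no boundary and equals $\Sigma$, which is excluded. So $X=\Sigma$ and the sheets are open. Fix a sheet $R_1$.

Let $U$ be the preimage of a small disc in $[R_1]$. Let $f:U\to D_1$ be the composition of $\Phi$ with an isothermal chart of the corresponding minimal disc. The map $f$ is continuous, proper, locally $W^{1,2}$ and weakly conformal, and its fibers are connected.

For a.e.\ $x$ there are arbitrarily small circles around $x$ on which $f$ differs from its linearization by $o(\text{radius})$ \cite[Lemma~A.4]{pr}. If $df(x)\ne0$, the connected fiber through $x$ lies inside these circles. Hence the sign of $\det df(x)$ equals the degree of the proper map $f$, and does not depend on $x$. Thus $f$ is holomorphic or antiholomorphic. It is injective because its fibers are connected. So $\Phi$ is harmonic on $R_1$, and $N=\theta_1$ a.e.\ there.

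Now let $x\in\bar R_1$. Take $\chi_k$ as in \eqref{cutoff}, with $\omega=U(x,2r)$ and $F=\Phi(E_1\cap\overline{U(x,r)})$. Along a subsequence, Lemma \ref{remov} applies on $U(x,r)$ with $\eta_k:=\uno_{R_1}\,\chi_k\circ\Phi$. So $R_1$ has full measure in $U(x,r)$, and $\Phi$ is harmonic there. In particular $\bar R_1$ is open, hence equal to $\Sigma$.
\end{proof}

As in \cite{pr}, a property holds for \emph{almost every domain} if it holds for $\{\varrho>t\}$, for every smooth $\varrho\ge0$ and a.e.\ $t>0$. For such domains, $\Phi(\de\omega)$ refers to the continuous representative of the trace.

\begin{thm}[arbitrary multiplicity]\label{sobolev}
Let $\Sigma$ be closed and let $\Phi,N$ be as above, with no continuity assumption. Assume that $\vfd_\omega$ is stationary in $\M\setminus\Phi(\de\omega)$ for almost every domain $\omega$. Then $\Phi$ is a smooth branched minimal immersion and $N$ is a.e.\ constant.
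\end{thm}

\begin{proof}
We first show that $\Phi$ is continuous. The argument in \cite{pr} relies on a lower density bound, so we need a different one.

In a conformal chart, let $\mathcal E$ be the Dirichlet integral of $\Phi$ on a small disc $D_{2\rho}(x)$. By the Courant--Lebesgue lemma, there is a disc $\omega=D_{\rho'}(x)$, with $\rho<\rho'<2\rho$, for which stationarity holds and
\[ \Phi(\de\omega)\subset B_\delta(p)\quad\text{for some }p,\qquad\delta:=C\sqrt{\mathcal E}+\rho. \]
By the area formula, $\vfd_\omega$ is rectifiable and is carried by a set of $\mathcal H^2$-measure at most $\mathcal E$.

Put $s:=1/h$ and $m(t):=\|\vfd_\omega\|(\R^q\setminus\bar B_t(p))$. We take $\rho$ so small that $4\delta<s$. By monotonicity on balls of radius $s/2$, the density of $\vfd_\omega$ outside $B_s(p)$ is at most $Cs^{-2}m(2\delta)$. Hence
\[ m(s)\le Cs^{-2}\mathcal E\,m(2\delta). \]
Next we test \eqref{stat} with $Z(a)=\chi(|a-p|)(a-p)$. Here $\chi$ vanishes on $[0,\delta]$, is nondecreasing on $[0,s]$, equals $1$ on $[2\delta,s]$ and decreases to $0$ on $[s,2s]$. The integrand is at least $\chi$ on $\bar B_s(p)$, and at least $-C$ outside. Therefore
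\[ m(2\delta)\le C\,m(s). \]
If $\mathcal E$ is small, the two inequalities force $m(2\delta)=0$. Since $N>0$, the function $(|\Phi-p|-2\delta)_+\in W^{1,2}_0(\omega)$ then has zero gradient, so it vanishes. Thus the essential oscillation of $\Phi$ on $D_\rho(x)$ tends to $0$ with $\rho$, locally uniformly in $x$. So $\Phi$ has a continuous representative.

Stationarity now extends to every open $\omega$, as in \cite{pr}. Given $Z$ supported away from $\Phi(\de\omega)$, choose a nonnegative $\varrho\in C^\infty_c(\omega)$ equal to $1$ on $\omega\cap\Phi^{-1}(\spt Z)$, and use the domain $\{\varrho>t\}$ for a suitable $t\in(0,1)$. Proposition \ref{conformal} completes the proof.
\end{proof}

\section{An application to the conductivity equation}\label{condsec}

The following result contains both Theorems 6.1 and 6.2 of \cite{pr}. As in that paper, we use the conjugate of a solution. Here it serves only to show that the solution is light.

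\begin{thm}[real conductivity in any codimension]\label{cond}
Let $N$ be a measurable function on $D_1$, bounded between two positive constants. Let $\Phi\in W^{1,2}(D_1,\R^q)$ be a nonconstant weakly conformal solution of $\dv(N\nabla\Phi)=0$. Then $N$ is a.e.\ constant and $\Delta\Phi=0$.
\end{thm}

\begin{proof}
The map $\Phi$ is continuous by elliptic regularity. Testing the equation with $\uno_\omega\,Z\circ\Phi$ shows that $\vfd_\omega$ is stationary away from $\Phi(\de\omega)$. So Proposition \ref{conformal} applies on $U(x,r)$, for small $r$, whenever $\{x\}$ is a component of a fiber of $\Phi$. It suffices to show that every point $x$ has this property.

Define $\Psi$ by $\nabla\Psi=N\nabla^\perp\Phi$, where $\nabla^\perp=(-\de_2,\de_1)$. This map is weakly conformal and solves $\dv(N^{-1}\nabla\Psi)=0$. The previous paragraph therefore applies to $\Psi$ as well.

We can assume that $\Phi^1$ is nonconstant. Then $\Phi^1+i\Psi^1$ is a nonconstant quasiregular map. Such a map has positive Jacobian a.e.\ and is a local quasiconformal homeomorphism outside a discrete set \cite{aim}. In particular, $d\Phi$ and $d\Psi$ have rank two a.e.

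Suppose that a fiber of $\Phi$ contains a nondegenerate continuum. Near a suitable point of it, we use the quasiconformal coordinates $(s,t):=(\Phi^1,\Psi^1)$. In these coordinates $\Phi$ is constant on a vertical segment, and the fibers of $\Psi$ lie in horizontal lines. Moreover, $\Psi$ is still locally $W^{1,2}$, with rank two a.e. By Fubini's theorem, on almost every horizontal line $\Psi$ is constant on no interval.

So some point of the vertical segment is a component of a fiber of $\Psi$. By Proposition \ref{conformal} applied to $\Psi$, the function $N$ is a.e.\ constant near this point. There $\Phi$ is a nonconstant conformal harmonic map, so it has discrete fibers. This contradicts its constancy on the segment.
\end{proof}

\appendix
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{definition}{0}

We prove here the topological facts used above.

\begin{lemma}[many disjoint Jordan curves]\label{curves}
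Let $\Sigma_0$ be a compact connected oriented surface and let $m\ge1$. There is $k$ such that any $k$ disjoint Jordan curves in the interior of $\Sigma_0$ satisfy one of the following:
\begin{itemize}
\item $m$ of the curves bound pairwise disjoint discs;
\item there are $m$ pairwise disjoint open annuli, each bounded by two of the curves and containing a third one.
\end{itemize}
\end{lemma}

\begin{proof}
Disjoint noncontractible Jordan curves fall into boundedly many isotopy classes. Those in one class can be ordered so that consecutive curves bound annuli with disjoint interiors. So a large number of noncontractible curves gives the second alternative.

The contractible curves bound discs, any two of which are nested or disjoint. (On the sphere, take the discs avoiding a fixed point off the curves.) A large family of such discs contains $m$ disjoint ones or $2m+1$ nested ones.
\end{proof}

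\begin{lemma}[straightening a graph]\label{graphs}
Let $G$ be a finite simple graph without isolated vertices. Assign a compact connected subset of $\Sigma$ to each vertex and each edge. Assume that two of these sets meet exactly when they correspond to a vertex and an incident edge.

Then, in arbitrarily small neighborhoods of the respective sets, there are disjoint piecewise linear trees for the vertices and disjoint piecewise linear arcs for the edges. Each arc joins the two corresponding trees and meets the trees only at its endpoints. In particular, $G$ embeds in every neighborhood of the union of the given sets. If all vertices have degree $2$ or $3$, the union of the trees and arcs can be taken homeomorphic to $G$.
\end{lemma}

\begin{proof}
Take connected open neighborhoods with the same intersection pattern, and mark a point in each nonempty intersection. In the neighborhood assigned to a vertex, join the marked points by a connected piecewise linear graph. In the one assigned to an edge, join the two marked points by a piecewise linear arc. Shorten each arc so that it meets the two vertex graphs only at its endpoints. Then replace each vertex graph by a minimal tree containing these endpoints.

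Contracting the trees gives an embedding of $G$. A minimal tree joining two or three points is an arc or a tripod, which proves the last statement.
\end{proof}

\begin{lemma}[three terminals]\label{three}
Let $\Delta_0,\Delta_1$ be disjoint closed discs in the interior of a compact oriented surface of genus $g$. Let $K_1,\dots,K_k$ be disjoint continua in this interior, each meeting both circles $\de\Delta_i$ and avoiding the interiors of the discs. Assume that a point $o\notin\bigcup_nK_n$ is joined to each $K_n$ by a path $\beta_n$ avoiding $\Delta_0$, $\Delta_1$ and the other continua. Then $k\le4g+2$.
\end{lemma}

\begin{proof}
In the complement of the two open discs, choose disjoint connected neighborhoods of the $K_n$, the $n$-th one missing $o$ and all $\beta_j$ with $j\ne n$. We can perturb the paths to be piecewise linear, keeping these properties. In the $n$-th neighborhood, choose a connected piecewise linear graph meeting both circles and $\beta_n$, and stop $\beta_n$ at its first contact with this graph.

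The two discs, the union of the stopped paths without their final points, and the $k$ graphs yield a $K_{3,k}$ minor. So $K_{3,k}$ embeds in a surface of genus $g$. Euler's formula for bipartite graphs gives $3k\le2(k+3)-4+4g$.
\end{proof}

\end{document}
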